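\documentclass[11pt,twoside,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{\mathbb R^n}}
\def\cc{{\mathbb C}}
\def\nn{{\mathbb N}}
\def\ca{{\mathcal A}}
\def\cb{{\mathcal B}}
\def\ck{{\mathcal K}}
\def\cR{{\mathcal R}}
\def\cl{{\mathcal L}}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\vez{\varepsilon}
\def\dt{\,\frac{dt}{t}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Sharp Dimensional Growth of Square Roots and Riesz Transforms
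Associated to Elliptic Operators
\footnotetext{\hspace{-0.35cm}2020 {\it Mathematics Subject Classification}.
Primary 42B37; Secondary 42B20, 47A60, 35J70.
\endgraf{\it Key words and phrases}. Kato square root problem, Riesz transform,
dimension-free estimate, degenerate elliptic operator, Wiener space.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13.8cm}
{\small{\bf Abstract}\quad
Let $L:=-\Div(A\nabla)$ be a uniformly elliptic operator on $\rn$ whose bounded
measurable coefficient matrix has its numerical range in the sector of half-angle
$\theta$. In this article, we show that the best constant in the Kato square root
estimate, and the largest possible norm of the Riesz transform $\nabla L^{-1/2}$ on
$L^2(\rn)$, are both $n^{\theta/\pi}$ up to a power of $\log n$. The lower bound holds
for real coefficients and for the degenerate operators $-w^{-1}\Div(wA\nabla)$ with any
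weight $w$. Thus Kato's estimate is not dimension-free, and it fails on the Wiener
space. For real symmetric coefficients, the Lipschitz constant of the map
$A\mapsto L^{1/2}$ has the exact order $\log n$. The upper bounds come from a short new
proof of the Kato conjecture that uses no stopping time.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

The Riesz transform $\nabla(-\Delta)^{-1/2}$ characterizes the Lebesgue and the Hardy
spaces on $\rn$; see \cite{FS72}. Stein \cite{S83} discovered that its $L^p$ bounds do
not depend on $n$. Bounds of this kind allow one to pass to infinitely many variables,
as in Meyer's inequalities \cite{Me84} on the Wiener space. Recently, Ouyang, Spector
and Stockdale \cite{OSS26} obtained a dimension-free weak type $(1,1)$ bound, and
Ouhabaz \cite{Ou26} proved weak type estimates for Riesz transforms of elliptic
operators.

When $-\Delta$ is replaced by an operator $L$ with rough coefficients, the Riesz
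transform still characterizes the associated Hardy spaces. This is due to Hofmann,
Mayboroda and McIntosh \cite{HMM11} in the uniformly elliptic case, and to Yang and
Zhang \cite{YZ16} in the degenerate case. These results rest on the Kato square root
estimate $\|L^{1/2}f\|_2\sim\|\nabla f\|_2$, which is the characterization for $p=2$.

We now describe the operators. Let $n,m\in\nn$ and
$$N:=nm,\qquad \ell:=\log(N+2).$$
A function $f:\rn\to\cc^m$ has a gradient with values in $(\cc^n)^m=\cc^N$; the case of
a single equation is $m=1$, $N=n$. For $\kappa\ge1$, let $\ca(\kappa)$ be the set of
all measurable $A:\rn\to\cc^{N\times N}$ such that, for almost every $x$ and all
$\xi\in\cc^N$,
\begin{equation}\label{ell}
\Re\la A(x)\xi,\xi\ra\ge|\xi|^2\quad\text{and}\quad|A(x)\xi|\le\kappa|\xi|.
\end{equation}
For $\theta\in[0,\pi/2)$, let $\ca(\kappa,\theta)$ consist of those $A\in\ca(\kappa)$
for which, in addition, $|\arg\la A(x)\xi,\xi\ra|\le\theta$ whenever $\xi\ne0$. The
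angle $\theta=0$ corresponds to Hermitian matrices, and
$\ca(\kappa)=\ca(\kappa,\arccos(1/\kappa))$.

By a \emph{weight} we mean a positive function $w$ with
$w,w^{-1}\in L^1_{\rm loc}(\rn)$. Muckenhoupt $A_2$ weights and Gaussian densities are
examples. Let $\mathcal H_0^1(w)$ be the closure of $C_c^\infty(\rn;\cc^m)$ in the norm
$\|f\|_{L^2(w)}+\|\nabla f\|_{L^2(w)}$. The operator
$$L_w:=-w^{-1}\Div(wA\nabla)$$
is the maximal accretive operator on $L^2(w)$ given by the form
$\int\la A\nabla f,\nabla g\ra w\,dx$ on $\mathcal H_0^1(w)$. We drop the index $w$
when $w\equiv1$.

\begin{defn}\label{defK}
The \emph{Kato constant} $\ck_w(A)$ and the \emph{Riesz constant} $\cR_w(A)$ are the
least numbers in $[0,\infty]$ such that, for all $f\in\Dom(L_w)$,
$$\|L_w^{1/2}f\|_{L^2(w)}\le\ck_w(A)\|\nabla f\|_{L^2(w)}\quad\text{and}\quad
\|\nabla f\|_{L^2(w)}\le\cR_w(A)\|L_w^{1/2}f\|_{L^2(w)}.$$
\end{defn}

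Thus $\cR_w(A)$ is the norm of $\nabla L_w^{-1/2}$. By duality (see Lemma \ref{dual}),
\begin{equation}\label{KR}
\kappa^{-1}\ck_w(A^*)\le\cR_w(A)\le\ck_w(A^*).
\end{equation}

The finiteness of these constants for $w\equiv1$ was Kato's conjecture. It was proved
by Coifman, McIntosh and Meyer \cite{CMM82} for $n=1$, and by Auscher, Hofmann, Lacey,
McIntosh and Tchamitchian \cite{AHLMT02} for all $n$. Systems and first order operators
are treated in \cite{AHMT01,AKM06}, and $A_2$ weights by Cruz-Uribe and Rios
\cite{CR15}. The proofs in higher dimensions cover $\cc^N$ by narrow cones and run a
stopping time argument in each cone, so the constants they give grow at least
exponentially with $N$. We know of no subexponential bound in the literature.

On the other hand, much of the $L^2$ theory is dimension-free. This includes the case
$\theta=0$, Kato's theorem \cite{Ka61} on the powers $L^\alpha$ with $\alpha<1/2$, and
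the bilinear embedding of Carbonaro and Dragi\v cevi\'c \cite{CD20}. It is natural to
ask whether the square root estimate is dimension-free as well and, if not, how its
constant grows. The following theorem answers both questions.

\begin{thm}\label{main}
There exist absolute constants $C,c>0$ such that, for all $n,m\in\nn$ and
$\theta\in[0,\pi/2)$, the following statements hold.

{\rm(i)} For all $\kappa\ge1$ and $A\in\ca(\kappa,\theta)$,
$$\ck(A)+\cR(A)\le C\kappa^{12}\,N^{\theta/\pi}\,[\log(N+2)]^{5\theta}.$$

{\rm(ii)} For every weight $w$, there exists a real matrix $A\in\ca(\sec\theta,\theta)$,
whose symmetric part is the identity, such that
$$\ck_w(A)\ge c(\cos\theta)^{3/2}N^{\theta/\pi}\quad\text{and}\quad
\cR_w(A^*)\ge c(\cos\theta)^{5/2}N^{\theta/\pi}.$$
\end{thm}

\begin{rem}
(i) Fix $\kappa>1$, let $\theta\le\arccos(1/\kappa)$, and let $\ck_N(\theta)$ be the
supremum of $\ck(A)$ over $\ca(\kappa,\theta)$. Theorem \ref{main} gives
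$$\lim_{N\to\infty}\frac{\log\ck_N(\theta)}{\log N}=\frac\theta\pi.$$
It also shows that $\ck_N(\theta_N)$ stays bounded if and only if $\theta_N\log N$ does.

(ii) We do not know whether the logarithm in Theorem \ref{main}(i) can be removed. The
upper bound is proved here only for $w\equiv1$.
\end{rem}

Let $\gamma$ be the standard Gaussian measure on $\rr^\nn$, $\nabla$ the Malliavin
gradient and $\mathbb D^{1,2}$ its domain in $L^2(\gamma)$. Maas and van Neerven
\cite{MN09} studied Riesz transforms on Wiener spaces for constant coefficients. With
variable coefficients, the analogue of Kato's conjecture is false, even for small real
perturbations of the Ornstein--Uhlenbeck operator.

\begin{cor}\label{wiener}
For every $\vez>0$, there exists a strongly measurable field $E$ of real antisymmetric
operators on $\ell^2$, with $\|E(x)\|\le\vez$, such that the operator
$L:=\nabla^*(I+E)\nabla$ on $L^2(\gamma)$ satisfies
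$\mathbb D^{1,2}\not\subset\Dom(L^{1/2})$.
\end{cor}

A classical motivation for the square root problem is the perturbation theory of wave
equations. There one needs $L^{1/2}$ to be a Lipschitz function of real symmetric
coefficients; see \cite{AT98}. Write $L_A$ to display the matrix, and let
$\cl_N(\kappa)$ be the least constant such that
$$\|L_A^{1/2}f-L_{A'}^{1/2}f\|_2\le\cl_N(\kappa)\|A-A'\|_\infty\|\nabla f\|_2$$
for all real symmetric $A,A'\in\ca(\kappa)$ and all $f\in H^1(\rn;\cc^m)$. For this
constant we obtain the exact order of growth.

\begin{thm}\label{lip}
There exist absolute constants $C,c>0$ such that, for all $n,m\in\nn$ and $\kappa\ge2$,
$$c\log(N+2)\le\cl_N(\kappa)\le C\kappa^{12}\log(N+2).$$
\end{thm}

The upper bounds follow by complex interpolation from the next estimate, in which the
angle does not appear. By Theorem \ref{main}(ii), its exponent $1/2$ cannot be replaced
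by a smaller one that is independent of $\kappa$.

\begin{thm}\label{key}
There exists an absolute constant $C$ such that, for all $A\in\ca(\kappa)$,
$$\ck(A)\le C\kappa^3\sqrt N\,\log(2\kappa n).$$
\end{thm}

The proof of Theorem \ref{key} does not use the known solutions of Kato's conjecture.
As in \cite{AT98,AHLMT02}, we reduce it to a Carleson measure estimate by freezing the
argument of an operator. The test functions are new. We take
$$V_t:=(I+t^2D^*D)^{-1}(hI),\qquad DF:=(\curl F,\ \Div AF),$$
where $h$ is a scalar bump. Since $D^*D$ is self-adjoint, the spectral theorem shows
that the columns of $V_t$ are, at most scales, almost gradients of solutions. Since its
resolvent is positive, the local averages of $V_t$ are invertible matrices at
\emph{every} point and scale. Hence no stopping time is needed. The price is that $V_t$
depends on $t$, and we control this dependence by a monotonicity formula (Lemma
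\ref{var}). This step was suggested by the subadditive energies of quantitative
homogenization; see Armstrong, Kuusi and Mourrat \cite{AKM19}.

The lower bounds transplant a quantitative form of McIntosh's abstract counterexample
\cite{Mc72} to differential operators. To do so we conjugate a constant matrix by
lacunary signs, a device used by Mei \cite{Mei06} for matrix paraproducts. Logarithmic
growth in the size of the matrices is known for those paraproducts; see also
\cite{NPTV02}.

This article is organized as follows. Section \ref{s2} contains the preliminaries on
square functions, exponential averages and the operator $D$. We prove Theorem \ref{key}
in Section \ref{s3}, Theorem \ref{main} in Section \ref{s4}, and Corollary \ref{wiener}
and Theorem \ref{lip} in Section \ref{s5}.

Finally, we fix some notation. The letters $C,c$ and the symbols $\ls$, $\gtrsim$,
$\sim$ always refer to \emph{absolute} constants. For functions, $\|\cdot\|$ and
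$\la\cdot,\cdot\ra$ are the norm and the inner product of $L^2(w)$, where $w\equiv1$
except in Subsections \ref{s2.1} and \ref{s4.2}. Operators act on matrix-valued
functions column by column, and such functions are measured in the Hilbert--Schmidt
norm. The operator norm of a matrix is $\|\cdot\|_{\rm op}$, and $e_1,\dots,e_N$ is the
standard basis of $\cc^N$. We let
$\curl F:=(\partial_iF^\alpha_j-\partial_jF_i^\alpha)_{i<j,\,\alpha}$, which is zero
when $n=1$.

\section{Preliminaries}\label{s2}

\subsection{Square functions and resolvents}\label{s2.1}

The following lemma is well known (see \cite{Mc86}). We recall why its constants are
absolute.

\begin{lem}\label{sq}
Let $L$ be a maximal accretive operator on a Hilbert space and $f\in\Dom(L^{1/2})$. Then
$$\|L^{1/2}f\|^2\sim\int_0^\infty\|tL(I+t^2L)^{-1}f\|^2\dt.$$
\end{lem}

\begin{proof}
The functions $\varphi_1(z):=z^{1/2}(1+z)^{-1}$ and $\varphi_2(z):=z(1+z)^{-2}$ are
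Laplace transforms of integrable functions. By Sz.-Nagy's dilation theorem,
$\varphi_j(t^2L)$ is therefore the compression of $\varphi_j(it^2H)$ for a self-adjoint
operator $H$. The spectral theorem gives
$\int_0^\infty\|\varphi_j(t^2L)g\|^2\dt\ls\|g\|^2$, and likewise for $L^*$. Taking
$j=1$ and $g=L^{1/2}f$ proves one inequality. For the other, use
\begin{equation}\label{rep}
L^{1/2}f=\lim_{\vez\to0}\frac{16}\pi\int_\vez^{1/\vez}
\varphi_2(t^2L)\,tL(I+t^2L)^{-1}f\dt.
\end{equation}
Pairing with a unit vector and applying the estimate for $\varphi_2(t^2L^*)$ bounds each
truncated integral by a constant times the square function.
\end{proof}

The next lemma goes back to Lions \cite{Li62}.

\begin{lem}\label{dual}
Let $A\in\ca(\kappa)$. If $\ck_w(A)<\infty$, then
$\mathcal H_0^1(w)\subset\Dom(L_w^{1/2})$ and the first inequality of Definition
\ref{defK} holds on $\mathcal H_0^1(w)$. Moreover, \eqref{KR} holds.
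\end{lem}

\begin{proof}
The first assertion holds because $\Dom(L_w)$ is dense in $\mathcal H_0^1(w)$ and
$L_w^{1/2}$ is closed. If $\ck_w(A^*)<\infty$ and $f\in\Dom(L_w)$, then
$$\|\nabla f\|^2\le\Re\la L_w^{1/2}f,(L_w^*)^{1/2}f\ra
\le\ck_w(A^*)\|L_w^{1/2}f\|\|\nabla f\|.$$
Conversely, for $f\in\Dom(L_w)$ and $g\in\Dom(L_w^*)$,
$$|\la L_w^{1/2}f,(L_w^*)^{1/2}g\ra|=|\la A\nabla f,\nabla g\ra|
\le\kappa\cR_w(A)\|L_w^{1/2}f\|\|\nabla g\|.$$
The functions $L_w^{1/2}f$ are dense in $(\ker L_w^*)^\perp=(\ker L_w)^\perp$, and this
space contains $(L_w^*)^{1/2}g$. Hence $\ck_w(A^*)\le\kappa\cR_w(A)$.
\end{proof}

For $t>0$ and $F\in L^2(w;\cc^N)$, let $\Theta_tF$ be the unique
$u\in\mathcal H_0^1(w)$ such that
\begin{equation}\label{Th}
\la u,v\ra+t^2\la A\nabla u,\nabla v\ra=-t\la AF,\nabla v\ra
\quad\text{for all }v\in\mathcal H_0^1(w).
\end{equation}
Taking $v=u$, we see that
\begin{equation}\label{Th1}
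\|\Theta_tF\|^2+t^2\|\nabla\Theta_tF\|^2\le\kappa^2\|F\|^2.
\end{equation}
For $f\in\mathcal H_0^1(w)$, we have
\begin{equation}\label{Th2}
\Theta_t\nabla f=-tL_w(I+t^2L_w)^{-1}f\quad\text{and}\quad
\|\Theta_t\nabla f\|\le2\|f\|/t.
\end{equation}

\subsection{Exponential averages}\label{s2.2}

In the rest of this section, $w\equiv1$. For $s>0$ and $|x|_1:=\sum_j|x_j|$, let
$$\rho_s(x):=(2s)^{-n}e^{-|x|_1/s}\quad\text{and}\quad P_sF:=\rho_s*F.$$
We use this kernel because $|\nabla\log\rho_s|=\sqrt n/s$ and because its averages form
a martingale (see the proof of Lemma \ref{carl}). The symbol of $P_s$ is
$p_s(\xi):=\prod_j(1+s^2\xi_j^2)^{-1}$. Let $\Psi_s$ be the Fourier multiplier with symbol
$$\psi_s:=-s\partial_sp_s=2p_s\sum_{j=1}^na_j,\qquad
a_j:=\frac{s^2\xi_j^2}{1+s^2\xi_j^2}.$$
Since $p_s=\prod_j(1-a_j)$ lies between $1-\sum_ja_j$ and $\exp(-\sum_ja_j)$, we have
\begin{equation}\label{psi}
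1-p_s\le s^2|\xi|^2,\qquad2p_s(1-p_s)\le\psi_s\le1,\qquad
\int_0^\infty\psi_s\,\frac{ds}s=1\quad(\xi\ne0).
\end{equation}
Define the local norm and the oscillation by
$$\|G\|_{x,s}^2:=P_s(|G|^2)(x),\qquad
\omega_s(G)^2:=\int_\rn\|G-G(x)\|^2_{x,s}\,dx=2\la(I-P_s)G,G\ra.$$
Then $\int\|G\|_{x,s}^2\,dx=\|G\|^2$ and, by \eqref{psi},
\begin{equation}\label{osc}
\omega_s(G)^2\le2s^2\|\nabla G\|^2\quad\text{and}\quad
\omega_s(P_sG)^2\le\la\Psi_sG,G\ra.
\end{equation}

\begin{lem}\label{high}
Let $A\in\ca(\kappa)$, $K\ge1$, $t>0$ and $F,\curl F\in L^2$. Then
$$\|\Theta_t(I-P_{Kt})F\|^2\ls\kappa^2t^2\|\curl F\|^2+
\kappa^2\int_0^1\min\{1,K\sigma\}^2\la\Psi_{\sigma Kt}F,F\ra\,\frac{d\sigma}\sigma.$$
\end{lem}

\begin{proof}
Let $Y:=(I-P_{Kt})F$ and write $Y=Y_0+\nabla y+Y_1$. Here $Y_0$ is the part of $Y$ with
frequencies $|\xi|\le1/t$, and $\nabla y+Y_1$ is the Helmholtz decomposition of the
rest. On $\{|\xi|>1/t\}$, we have $|\widehat y|\le|\widehat Y|/|\xi|$ and
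$|\widehat{Y_1}|\le t|\widehat{\curl Y}|$. Thus \eqref{Th1} and \eqref{Th2} give
$$\|\Theta_tY\|\ls\kappa\|(I-t^2\Delta)^{-1/2}Y\|+\kappa t\|\curl F\|.$$
It remains to show that
$$\frac{1-p_{Kt}(\xi)}{1+t^2|\xi|^2}\le4e\int_0^{Kt}\min\{1,r/t\}^2\psi_r(\xi)\,\frac{dr}r.$$
When $r|\xi|\le1$, we have $p_r\ge1/e$ and hence $\psi_r\ge r^2|\xi|^2/e$. If
$t|\xi|>1$, the range $r<1/|\xi|$ therefore contributes at least $(4et^2|\xi|^2)^{-1}$
to the integral. If $t|\xi|\le1$, the range $r<t$ contributes at least
$t^2|\xi|^2/(4e)\ge(1-p_t)/(4e)$, and the range $t<r<Kt$ contributes $p_t-p_{Kt}$.
\end{proof}

We also need a dimension-free Carleson embedding. Its proof is the Bellman function
argument of Nazarov and Treil \cite{NT97}.

\begin{lem}\label{carl}
Let $b_s(x)\ge0$ be measurable, with $\int_0^SP_Sb_s(x)\,\frac{ds}s\le\mathcal C$ for
all $x\in\rn$ and $S>0$. Then, for all $F\in L^2$,
$$\int_0^\infty\int_\rn P_sb_s(x)\,|P_sF(x)|^2\,dx\,\frac{ds}s\le4\,\mathcal C\|F\|^2.$$
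\end{lem}

\begin{proof}
We may assume that $\mathcal C=1$. For $r<s$, the identity
$$\frac{1+r^2\xi_j^2}{1+s^2\xi_j^2}=\frac{r^2}{s^2}+
\Big(1-\frac{r^2}{s^2}\Big)\frac1{1+s^2\xi_j^2}$$
shows that $\rho_s=\nu*\rho_r$ for a probability measure $\nu$. Let
$M_s:=\int_0^sP_sb_\tau\,\frac{d\tau}\tau\le1$. Then $M_s=\nu*M_r+E$, where
$E:=\int_r^sP_sb_\tau\,\frac{d\tau}\tau$. By the Cauchy--Schwarz inequality,
$$\frac{|P_sF|^2}{1+M_s}+\frac E4|P_sF|^2\le\frac{|\nu*P_rF|^2}{1+\nu*M_r}
\le\nu*\frac{|P_rF|^2}{1+M_r}.$$
Integrate in $x$, take $r=q^{k-1}$ and $s=q^k$ with $q>1$, and sum over $k\in\mathbb Z$.
The sum telescopes, so
$$\sum_k\int_{q^{k-1}}^{q^k}\int_\rn P_{q^k}b_\tau\,|P_{q^k}F|^2\,dx\,\frac{d\tau}\tau
\le4\|F\|^2.$$
Now let $q\downarrow1$ and apply Fatou's lemma.
\end{proof}

\subsection{A self-adjoint companion of $L$}\label{s2.3}

Let $A\in\ca(\kappa)$. Define $DF:=(\curl F,\Div AF)$ for those $F\in L^2(\rn;\cc^N)$
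for which both distributions belong to $L^2$. This operator is closed. If $F\in H^1$
and $u:=\Theta_tF$, then \eqref{Th} shows that
\begin{equation}\label{X}
X:=F+t\nabla u\in\Dom(D),\qquad\curl X=\curl F,\qquad t\Div AX=u.
\end{equation}
By \eqref{Th1}, $t\nabla u\to0$ weakly as $t\to0$, so $\Dom(D)$ is dense. Thus $D^*D$ is
self-adjoint and nonnegative. Let
$$R_t:=(I+t^2D^*D)^{-1},\qquad\cb_t:=tDR_t,\qquad\tn X^2:=\|X\|^2+t^2\|DX\|^2.$$
The field $R_tF$ is characterized by
\begin{equation}\label{Rt}
\la R_tF,Z\ra+t^2\la DR_tF,DZ\ra=\la F,Z\ra\quad\text{for all }Z\in\Dom(D).
\end{equation}
By the spectral theorem, $t\partial_tR_t=-2\cb_t^*\cb_t$ and, for $\sigma\in(0,1)$,
\begin{equation}\label{spec}
\int_0^\infty\|\cb_tF\|^2\dt\le\frac12\|F\|^2,\qquad
\int_0^\infty\|(R_{\sigma t}-R_t)F\|^2\dt\le\|F\|^2\log\frac1\sigma.
\end{equation}
For the second bound, note that $(1+\sigma^2t^2\lambda)^{-1}-(1+t^2\lambda)^{-1}$ lies
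in $[0,1]$ and has integral $\log(1/\sigma)$ against $dt/t$ when $\lambda>0$.

The next lemma is the usual exponential perturbation argument.

\begin{lem}\label{conj}
Let $\phi$ be real and Lipschitz, with $t|\nabla\phi|\le\vez\le1/(8\kappa)$.

{\rm(i)} If $F,e^\phi F\in L^2$, then $\|e^\phi\Theta_tF\|\le2\kappa\|e^\phi F\|$ and
$\|e^\phi\cb_tF\|\le3\|e^\phi F\|$.

{\rm(ii)} If $F,G,e^{-\phi}F,e^\phi G\in L^2$, then
$|\la R_t(e^{-\phi}F),e^\phi G\ra-\la R_tF,G\ra|\le6\kappa\vez\|F\|\|G\|$.
\end{lem}

\begin{proof}
By truncation, Fatou's lemma and dominated convergence, we may assume that $\phi$ is
bounded. Multiplication by $e^{\pm\phi}$ preserves $\Dom(D)$, and
$D(e^\phi Z)=e^\phi(D+\Gamma)Z$, where
$\Gamma Z:=(\nabla\phi\wedge Z,\nabla\phi\cdot AZ)$. We have
$t\|\Gamma\|\le\delta:=2\kappa\vez\le1/4$. By \eqref{Rt}, the field
$X:=e^\phi R_t(e^{-\phi}F)$ satisfies
$$\la X,Z\ra+t^2\la(D-\Gamma)X,(D+\Gamma)Z\ra=\la F,Z\ra\quad\text{for all }Z\in\Dom(D).$$
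The terms containing $\Gamma$ are bounded by $(\delta+\delta^2)\tn X\,\tn Z$. Taking
$Z=X$ gives $\tn X\le2\|F\|$. Subtracting \eqref{Rt} then gives
$\tn{X-R_tF}\le3\delta\|F\|$, which proves (ii). Also,
$e^\phi\cb_t(e^{-\phi}F)=t(D-\Gamma)X$ has norm at most $3\|F\|$.

Similarly, $u:=e^\phi\Theta_t(e^{-\phi}F)$ satisfies
$$\|u\|^2+t^2\la A(\nabla u-u\nabla\phi),\nabla u+u\nabla\phi\ra
=-t\la AF,\nabla u+u\nabla\phi\ra.$$
With $U^2:=\|u\|^2+t^2\|\nabla u\|^2$, this yields
$[1-\kappa(\vez+\vez^2)]U^2\le\kappa(1+\vez)\|F\|U$. Hence $U\le2\kappa\|F\|$.
\end{proof}

From now on, let
\begin{equation}\label{Kdef}
K:=240\kappa^3\sqrt n.
\end{equation}
Let $T\in\{\Theta_t,\cb_t\}$, and put $C_T:=2\kappa$ or $C_T:=3$, respectively. By Lemma
\ref{conj}(i), for all $s\ge Kt$ and $x\in\rn$,
\begin{equation}\label{loc}
\|TG\|_{x,s}\le C_T\|G\|_{x,s}.
\end{equation}
Thus $T$ extends to constant functions: for $v\in\cc^N$, the function $Tv$ is the limit
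of $T(v\mathbf 1_{B(0,r)})$, as $r\to\infty$, in each of the norms $\|\cdot\|_{x,s}$.
Let $TI$ be the matrix with columns $Te_j$, so that $Tv=(TI)v$.

\begin{lem}\label{freeze}
Let $T$ be as above, $s\ge Kt$, and let $G\in L^2$ be vector- or matrix-valued. Then
$$\left|\,\|TG\|-\Big[\int_\rn\|(TI)G(x)\|_{x,s}^2\,dx\Big]^{1/2}\right|
\le C_T\,\omega_s(G),$$
where $G(x)$ is regarded as a constant in the local norm.
\end{lem}

\begin{proof}
By \eqref{loc}, $\|TG-(TI)G(x)\|_{x,s}\le C_T\|G-G(x)\|_{x,s}$. Take the $L^2$ norm in $x$.
\end{proof}

\section{Proof of Theorem \ref{key}}\label{s3}

Throughout this section, $A\in\ca(\kappa)$, $K$ is as in \eqref{Kdef}, and the scales $s$
and $t$ are linked by $s=Kt$. The main step is the following Carleson measure estimate.

\begin{prop}\label{car}
For all $x_0\in\rn$ and $S>0$,
$$\int_0^{S/K}\|\Theta_tI\|_{x_0,S}^2\dt\ls\kappa^6N(\log K)^2.$$
\end{prop}

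Fix $x_0$ and $S$, and let
$$h:=\rho_S(x_0-\cdot)^{1/2},\qquad t_0:=\frac S{2nK},\qquad
V_t:=R_t(hI),\qquad W_t:=P_sV_t.$$
Then $\|h\|=1$, $\|hI\|^2=N$ and $|\nabla\log h|=\sqrt n/(2S)$. Since
$h(x-z)/h(x)$ lies between $e^{-|z|_1/(2S)}$ and $e^{|z|_1/(2S)}$, and
$\int\rho_s(z)e^{a|z|_1}\,dz=(1-as)^{-n}$ for $a<1/s$, we have, for $t\le t_0$,
\begin{equation}\label{h}
h/2\le P_sh\le2h\quad\text{and}\quad P_s(h^2)\ge h^2/2.
\end{equation}
Let $d(t):=\|\cb_t(hI)\|=t\|DV_t\|$. By \eqref{spec} and \eqref{osc},
\begin{equation}\label{d}
\int_0^\infty d(t)^2\dt\le\frac N2\quad\text{and}\quad
\int_0^{t_0}\omega_s(h)^2\dt\le1.
\end{equation}

We first show that the matrix $W_t(x)/h(x)$ is bounded and invertible.

\begin{lem}\label{inv}
For all $t\le t_0$, $x\in\rn$ and $v\in\cc^N$,
$$\frac{h(x)}{80\kappa^2}|v|\le|W_t(x)v|\le4h(x)|v|.$$
\end{lem}

\begin{proof}
Let $k:=[h\rho_s(x-\cdot)]^{1/2}$, $e^\phi:=[\rho_s(x-\cdot)/h]^{1/2}$ and
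$\vez:=\sqrt n/K=1/(240\kappa^3)$. Then $t|\nabla\phi|\le\vez$, $t|\nabla k|\le\vez k$
and $\|k\|^2=P_sh(x)$. For unit vectors $v$ and $v'$,
$$\la W_t(x)v,v'\ra=\la R_t(e^{-\phi}kv),e^\phi kv'\ra.$$
Hence Lemma \ref{conj}(ii) gives
\begin{equation}\label{inv1}
|\la W_t(x)v,v'\ra-\la R_t(kv),kv'\ra|\le\frac{\|k\|^2}{40\kappa^2}.
\end{equation}
As $\|R_t\|\le1$, the upper bound follows from \eqref{h}.

For the lower bound, take $F:=kv$, and let $u$ and $X$ be as in \eqref{X}. Both
$t\|\curl F\|$ and $t\|\Div F\|$ are at most $\vez\|k\|$. By \eqref{Th1},
$$\tn X^2\le(2+2\kappa^2+\vez^2)\|k\|^2\le5\kappa^2\|k\|^2$$
and
$$|\la F,X\ra|=\big|\|k\|^2-t\la\Div F,u\ra\big|\ge(1-\kappa\vez)\|k\|^2\ge\|k\|^2/2.$$
By \eqref{Rt} and the Cauchy--Schwarz inequality,
$$|\la F,X\ra|^2\le\tn{R_tF}^2\,\tn X^2=\la R_tF,F\ra\,\tn X^2.$$
Thus $\la R_tF,F\ra\ge\|k\|^2/(20\kappa^2)$. We conclude by using \eqref{inv1} with
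$v'=v$, and then \eqref{h}.
\end{proof}

Next we bound the part of $V_t$ that oscillates at scale $s$. Let
$a(t)^2:=\la\Psi_sV_t,V_t\ra$. By \eqref{osc},
\begin{equation}\label{oscW}
\omega_s(W_t)\le a(t).
\end{equation}

\begin{lem}\label{var}
We have $\displaystyle\int_0^{t_0}a(t)^2\dt\ls N$.
\end{lem}

\begin{proof}
Let $t\le t_0$. Lemma \ref{freeze}, with $T=\cb_t$ and $G=hI$, gives
$$\Big[\int_\rn h(x)^2\|\cb_tI\|_{x,s}^2\,dx\Big]^{1/2}\le d(t)+3\sqrt N\,\omega_s(h).$$
Apply the same lemma with $G=W_t$. By Lemma \ref{inv},
$\|(\cb_tI)W_t(x)\|_{x,s}\le4h(x)\|\cb_tI\|_{x,s}$. Together with \eqref{oscW}, this
shows that
\begin{equation}\label{BW}
\|\cb_tW_t\|\le4d(t)+12\sqrt N\,\omega_s(h)+3a(t).
\end{equation}
Now consider $\Phi(t):=\la P_{Kt}V_t,V_t\ra$, which takes its values in $[0,N]$. Since
$t\partial_tP_{Kt}=-\Psi_s$ and $t\partial_tV_t=-2\cb_t^*\cb_t(hI)$, we have
$$t\Phi'(t)=-a(t)^2-4\Re\la\cb_t(hI),\cb_tW_t\ra.$$
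By \eqref{BW} and Young's inequality,
$$t\Phi'(t)\le-\tfrac12a(t)^2+C\big[d(t)^2+N\omega_s(h)^2\big].$$
Integrate against $dt/t$ over $(\delta,t_0)$, use \eqref{d}, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{car}]
By \eqref{loc}, the range $t_0<t<S/K$ contributes at most $4\kappa^2N\log(2n)$. Let
$t\le t_0$. For matrices $\mathsf G$ and $\mathsf W$, the Hilbert--Schmidt norm of
$\mathsf{GW}$ is at least that of $\mathsf G$ times the least singular value of
$\mathsf W$. Therefore \eqref{h}, Lemma \ref{inv}, Lemma \ref{freeze} and \eqref{oscW}
give
\begin{align*}
\|\Theta_tI\|_{x_0,S}^2&\le2\int_\rn h(x)^2\|\Theta_tI\|^2_{x,s}\,dx
\ls\kappa^4\int_\rn\|(\Theta_tI)W_t(x)\|_{x,s}^2\,dx\\
&\ls\kappa^4\big[\|\Theta_tW_t\|^2+\kappa^2a(t)^2\big].
\end{align*}
In view of Lemma \ref{var}, it suffices to prove that
\begin{equation}\label{ThW}
\int_0^{t_0}\|\Theta_tW_t\|^2\dt\ls\kappa^2N(\log K)^2.
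\end{equation}

Write $W_t=V_t-(I-P_s)V_t$. Since $\Div AV_t\in L^2$, we have
$\Theta_tV_t=t(I+t^2L)^{-1}\Div AV_t$, so $\|\Theta_tV_t\|\le d(t)$. Also
$t\|\curl V_t\|\le d(t)$. For $\sigma\in(0,1)$, the bound $0\le\Psi_{\sigma s}\le I$ gives
$$\la\Psi_{\sigma s}V_t,V_t\ra\le2a(\sigma t)^2+2\|V_t-V_{\sigma t}\|^2.$$
Hence, by Lemma \ref{high},
$$\|\Theta_tW_t\|^2\ls\kappa^2d(t)^2+\kappa^2\int_0^1\min\{1,K\sigma\}^2
\big[a(\sigma t)^2+\|V_t-V_{\sigma t}\|^2\big]\frac{d\sigma}\sigma.$$
By \eqref{d}, Lemma \ref{var} and \eqref{spec}, the left-hand side of \eqref{ThW} is at
most a constant times
$$\kappa^2N+\kappa^2N\int_0^1\min\{1,K\sigma\}^2\Big(1+\log\frac1\sigma\Big)
\frac{d\sigma}\sigma\ls\kappa^2N(\log K)^2.$$
This proves \eqref{ThW} and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $f\in\Dom(L)$ and $F:=\nabla f$. Since $\curl F=0$, Lemma \ref{high} and \eqref{psi}
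give
$$\int_0^\infty\|\Theta_t(I-P_s)F\|^2\dt\ls\kappa^2\log K\,\|F\|^2.$$
Let $b_s:=|\Theta_{s/K}I|^2$. By Lemma \ref{freeze} and \eqref{osc},
$$\|\Theta_tP_sF\|^2\ls\int_\rn P_sb_s\,|P_sF|^2\,dx+\kappa^2\la\Psi_sF,F\ra.$$
Proposition \ref{car} is the hypothesis of Lemma \ref{carl}, with
$\mathcal C\ls\kappa^6N(\log K)^2$. Using that lemma and \eqref{psi}, we obtain
$$\int_0^\infty\|\Theta_t\nabla f\|^2\dt\ls\kappa^6N(\log K)^2\|\nabla f\|^2.$$
Since $\log K\ls\log(2\kappa n)$, the theorem follows from \eqref{Th2} and Lemma \ref{sq}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{The upper bound}\label{s4.1}

\begin{lem}\label{hol}
Let $z\mapsto A_z$ be a holomorphic map from an open subset of $\cc$ into
$L^\infty(\rn;\cc^{N\times N})$, such that $\Re A_z$ is bounded below by a positive
constant, locally uniformly in $z$. Then, for every $f\in H^1$, the map
$z\mapsto L_{A_z}^{1/2}f\in L^2$ is holomorphic.
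\end{lem}

\begin{proof}
By Theorem \ref{key} and Lemma \ref{dual}, $\|L_{A_z}^{1/2}f\|$ is locally bounded. The
resolvents of $L_{A_z}$ are holomorphic in $z$, and hence so are the truncated integrals
in \eqref{rep}. These integrals are locally uniformly bounded, by the proof of Lemma
\ref{sq}. Vitali's theorem gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The class $\ca(\kappa,\theta)$ is closed under adjoints, so by \eqref{KR} it suffices to
bound $\ck(A)$. If $\theta=0$, then $L$ is self-adjoint and $\ck(A)\le\sqrt\kappa$. The
asserted bound increases with $\theta$, so we may assume that
$0<\theta\le\arccos(1/\kappa)$.

Write $A=\mathsf S^{1/2}(I+i\tan\Xi)\mathsf S^{1/2}$, where $\mathsf S:=(A+A^*)/2$ and
$\Xi(x)$ is Hermitian with $\|\Xi\|_{\rm op}\le\theta$. The matrix
$B:=(\cos\Xi)^{-1/2}\mathsf S^{1/2}$ satisfies $|\xi|\le|B\xi|\le\kappa|\xi|$. For
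$|\Im z|<\pi/2$, let
$$A_z:=B^*e^{z\Xi/\theta}B,$$
so that $A_{i\theta}=A$. Let $\eta:=1/(2\kappa\ell)$ and $\theta_1:=\pi/2-\eta$. Then
$\theta_1>\max\{1,\theta\}$ and $\cos\theta_1\ge1/(4\kappa\ell)$.

For $z=a+ib$ with $0\le b\le\theta_1$, we have $\Re A_z\ge e^{-|a|}\cos\theta_1$ and
$\|A_z\|_{\rm op}\le\kappa^2e^{|a|}$. Thus a multiple $\lambda A_z$, with $\lambda\ge1$,
belongs to $\ca(4\kappa^3\ell e^{2|a|})$. Since $\ck(\lambda A_z)=\sqrt\lambda\,\ck(A_z)$,
Theorem \ref{key} gives
$$\ck(A_z)\ls\kappa^{12}\ell^5\sqrt N\,e^{8|a|}.$$
When $b=0$, the matrix $A_z$ is Hermitian, so $\ck(A_z)\le\kappa e^{|a|/2}$.

By Lemma \ref{hol}, we may apply the three lines theorem to
$e^{-z^2}\la L_{A_z}^{1/2}f,g\ra$ on the strip $0\le\Im z\le\theta_1$. With
$\tau:=\theta/\theta_1$, it yields
$$\ck(A)\ls\kappa^{12}\ell^{5\tau}N^{\tau/2}.$$
Finally, $\tau\le\theta$, $\tau/2=(\theta+\eta\tau)/\pi\le\theta/\pi+\eta$ and
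$N^\eta\le e$.
\end{proof}

\subsection{The lower bound}\label{s4.2}

We need a sectorial matrix with a large triangular factor. It comes from the classical
Wiener--Hopf factorization of a symbol with one jump.

\begin{lem}\label{toep}
Let $\theta\in[0,\pi/2)$. There exist real invertible $N\times N$ matrices $\mathsf L$
and $\mathsf U$, lower and upper triangular respectively and with the same diagonal,
such that $\mathsf B:=\mathsf{LU}$ satisfies
$$\mathsf B+\mathsf B^T=2I,\qquad\|\mathsf B-I\|_{\rm op}\le\tan\theta,\qquad
\|\mathsf U\|_{\rm op}\ge\Big(\frac{\cos\theta}2\Big)^{1/2}N^{\theta/\pi}.$$
\end{lem}

\begin{proof}
Let $\beta:=\theta/\pi<1/2$. Identify $q\in\cc^N$ with the polynomial
$\sum_jq_j\zeta^{j-1}$ on the unit circle, which carries normalized arc length. Let
$\Pi$ be the projection onto the nonnegative frequencies. Define
$$\mathsf U_0q:=\Pi\big[(1-\bar\zeta)^{-\beta}q\big],\qquad u:=(1-\zeta)^\beta\,\mathsf U_0q,$$
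and let $\mathsf B_0q$ be the vector of the first $N$ Taylor coefficients of $u$. Then
$\mathsf B_0=\mathsf L_0\mathsf U_0$, where $\mathsf L_0$ and $\mathsf U_0$ are real,
lower and upper triangular, with unit diagonal.

The function $\varsigma:=(1-\bar\zeta)^\beta(1-\zeta)^{-\beta}$ satisfies
$|\varsigma|=1$ and $|\arg\varsigma|\le\theta$. Multiplication by $(1-\bar\zeta)^\beta$
preserves the negative frequencies, so
$\Pi(\varsigma u)=\Pi[(1-\bar\zeta)^\beta\mathsf U_0q]=q$. Therefore
$$\la\mathsf B_0q,q\ra=\la u,q\ra=\int\bar\varsigma\,|u|^2.$$
It follows that the numerical range of $\mathsf B_0$ lies in the sector
$|\arg z|\le\theta$, and that
$\cos\theta\,\|u\|^2\le\Re\la\mathsf B_0q,q\ra\le\|u\||q|$. Hence the symmetric part of
$\mathsf B_0$ is positive definite and at most $\sec\theta$. Write it as
$\mathsf C^T\mathsf C$ with $\mathsf C$ upper triangular, and put
$\mathsf L:=(\mathsf C^T)^{-1}\mathsf L_0$ and $\mathsf U:=\mathsf U_0\mathsf C^{-1}$.
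These matrices have the same diagonal. Their product has symmetric part $I$ and
numerical range in the same sector, so $\|\mathsf B-I\|_{\rm op}\le\tan\theta$. Moreover,
$\|\mathsf U\|_{\rm op}\ge\sqrt{\cos\theta}\,\|\mathsf U_0\|_{\rm op}$.

The entries of $\mathsf U_0(1,\dots,1)^T$ are the first $N$ Taylor coefficients of
$(1-z)^{-1-\beta}$, in reverse order. By Bernoulli's inequality, the coefficient of
$z^J$ is $\prod_{l=1}^J(1+\beta/l)\ge(J+1)^\beta$. Thus
$\|\mathsf U_0\|_{\rm op}^2\ge N^{-1}\sum_{l=1}^Nl^{2\beta}\ge N^{2\beta}/2$.
\end{proof}

Let $e_j$ correspond to the derivative $\partial_{i_j}$ of the component $\alpha_j$, and
let $\mathbf e_1,\dots,\mathbf e_m$ be the basis of $\cc^m$. For a large parameter $M$
and $j\in\{1,\dots,N\}$, let
\begin{equation}\label{signs}
\lambda_j:=M^{N+1-j},\qquad\phi_j(x):=\lambda_jx_{i_j},\qquad
r_j:=\sgn\cos\phi_j,\qquad\Sigma:=\mathrm{diag}(r_1,\dots,r_N).
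\end{equation}
The Lipschitz function $\tau_j:=\lambda_j^{-1}\arcsin(\sin\phi_j)$ satisfies
$|\tau_j|\le2/\lambda_j$ and $\nabla(\tau_j\mathbf e_{\alpha_j})=r_je_j$. Below, $o(\cdot)$
refers to $M\to\infty$ with all other parameters fixed. For functions it is understood
in the norm of $L^2(w)$.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\mathsf B=\mathsf{LU}$ be as in Lemma \ref{toep}, and put
$$A:=\Sigma\mathsf B\Sigma.$$
Then $A$ is real, has symmetric part $I$ and belongs to $\ca(\sec\theta,\theta)$. Fix a
real $\chi\in C_c^\infty(\rn)$ with $\|\chi\|=1$, and a real unit vector $v$ with
$|\mathsf Uv|=\|\mathsf U\|_{\rm op}$. Let
$$f:=\chi\sum_{j=1}^Nv_j\tau_j\mathbf e_{\alpha_j}.$$
Like every compactly supported Lipschitz function, $f$ belongs to $\mathcal H_0^1(w)$,
and $\nabla f=\chi\Sigma v+o(1)$. We claim that, for each $k\in\{1,\dots,N\}$,
\begin{equation}\label{claim}
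\liminf_{M\to\infty}\ \inf_{1\le\lambda_kt\le2}\|\Theta_t\nabla f\|
\ge\frac{2\cos\theta}{3\pi}|(\mathsf Uv)_k|.
\end{equation}
The $N$ ranges of $t$ are disjoint for $M>2$. So, for large $M$, \eqref{claim} gives
$$\int_0^\infty\|\Theta_t\nabla f\|^2\dt\gtrsim\cos^2\theta\,\|\mathsf U\|_{\rm op}^2\|\nabla f\|^2.$$
By \eqref{Th2} and Lemmas \ref{sq}, \ref{dual} and \ref{toep}, this proves the bound for
$\ck_w(A)$. The bound for $\cR_w(A^*)$ then follows from \eqref{KR}.

To prove \eqref{claim}, we test \eqref{Th} with an approximate solution of the adjoint
equation. Let $y$ and $z$ be the $k$-th rows of $\mathsf L^{-1}$ and $\mathsf U$. Then
$z=\mathsf B^Ty$, $y_j=0$ for $j>k$, and $z_j=0$ for $j<k$. Hence
$|y|^2=y\cdot z=y_kz_k=1$ and $|z|\le\sec\theta$. Let $\eta:=|\cos\phi_k|$ and
$$g:=\chi\Big[y_k\frac{\sin\phi_k}{\lambda_k}\mathbf e_{\alpha_k}
+\eta\sum_{j<k}y_j\tau_j\mathbf e_{\alpha_j}\Big].$$
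Since $\lambda_k/\lambda_j\le1/M$ for $j<k$, we have
\begin{equation}\label{g}
\lambda_k\|g\|\le1+o(1),\qquad\nabla g=\chi\eta\Sigma y+o(1),\qquad
A^*\nabla g=\chi\eta\Sigma z+o(1).
\end{equation}
As $\eta\to2/\pi$ weak-$*$ in $L^\infty$, it follows that
\begin{equation}\label{fg}
\la A\nabla f,\nabla g\ra=\frac2\pi\,z\cdot v+o(1)=\frac2\pi(\mathsf Uv)_k+o(1).
\end{equation}

Fix $\delta\in(0,1)$. Since $C_c^\infty(\rn)$ is dense in $L^2(w^{-1})$, there exists
$\widetilde\chi\in C_c^\infty(\rn)$ with $\|\widetilde\chi/w-\chi\|\le\delta$. Let
$\widetilde r_j:=\max\{-1,\min\{1,\delta^{-1}\cos\phi_j\}\}$ and
$$Z:=\frac{\widetilde\chi}w\Big[z_k\cos\phi_k\,e_k+\eta\sum_{j>k}z_j\widetilde r_je_j\Big].$$
We have $\widetilde r_j=r_j$ outside $\{|\cos\phi_j|<\delta\}$, and the indicator of this
set converges weak-$*$ to a constant at most $\delta$. Thus, by \eqref{g},
\begin{equation}\label{Z1}
\|A^*\nabla g-Z\|\le2\sqrt\delta\,\sec\theta+o(1).
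\end{equation}
The field $wZ$ is Lipschitz and compactly supported. In $w^{-1}\Div(wZ)$, the terms in
which the derivative falls on $\widetilde\chi$ or on $\widetilde r_j$, $j>k$, are
$o(\lambda_k)$. The other terms require $i_j=i_k$, which happens for at most one $j$ in
each component. Hence
\begin{equation}\label{Z2}
\|w^{-1}\Div(wZ)\|\le(1+\delta)\lambda_k\sec\theta+o(\lambda_k).
\end{equation}

Now let $1\le\lambda_kt\le2$ and $u:=\Theta_t\nabla f$. By \eqref{Th} and an integration
by parts,
$$|\la A\nabla f,\nabla g\ra|\le\|u\|\Big[\frac{\|g\|}t+t\|w^{-1}\Div(wZ)\|\Big]
+t\|\nabla u\|\,\|A^*\nabla g-Z\|.$$
By \eqref{Th1}, $t\|\nabla u\|\le\sec\theta+o(1)$. Inserting \eqref{g}--\eqref{Z2}, we get
$$\frac2\pi|(\mathsf Uv)_k|\le\big[1+2(1+\delta)\sec\theta+o(1)\big]\|u\|
+2\sqrt\delta\,\sec^2\theta+o(1),$$
uniformly in $t$. The function $u$ does not depend on $\delta$. Letting $M\to\infty$ and
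then $\delta\to0$ proves \eqref{claim}, and completes the proof of Theorem \ref{main}.
\end{proof}

\section{Proofs of Corollary \ref{wiener} and Theorem \ref{lip}}\label{s5}

\begin{proof}[Proof of Corollary \ref{wiener}]
Split the coordinates into blocks of lengths $n=1,2,\dots$. Let $w_n$ be the Gaussian
density on $\rn$, and let $A_n$ be given by Theorem \ref{main}(ii) with $m=1$, $w=w_n$
and $\tan\theta=\vez$. Let $I+E$ be block diagonal, with $n$-th block $A_n$ evaluated at
the variables of that block.

If $u$ depends only on the $n$-th block, then
$\la(I+E)\nabla u,\nabla v\ra=\la A_n\nabla u,\nabla v_n\ra$, where $v_n$ is the
conditional expectation of $v$ given that block. So, on functions of the $n$-th block,
the resolvents and the square root of $L$ agree with those of
$-w_n^{-1}\Div(w_nA_n\nabla)$.

Suppose that $\mathbb D^{1,2}\subset\Dom(L^{1/2})$. By the closed graph theorem, the
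identity $L^{1/2}1=0$ and the Gaussian Poincar\'e inequality, $\|L^{1/2}f\|$ is then at
most a fixed multiple of $\|\nabla f\|$. Thus $\sup_n\ck_{w_n}(A_n)<\infty$, which
contradicts Theorem \ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
For the upper bound, let $\delta:=\|A-A'\|_\infty>0$ and $A_z:=A+z(A'-A)$. If $z$ is
within distance $1/(2\delta\ell)$ of $[0,1]$, then $2A_z\in\ca(3\kappa,1/\ell)$. Since
$N^{1/(\pi\ell)}\ell^{5/\ell}\ls1$, Theorem \ref{main}(i) gives
$\ck(A_z)\ls\kappa^{12}$. By Lemma \ref{hol} and Cauchy's estimate,
$$\|\partial_zL_{A_z}^{1/2}f\|\ls\kappa^{12}\delta\ell\,\|\nabla f\|
\quad\text{for }z\in[0,1].$$
It remains to integrate over $[0,1]$.

For the lower bound, write $\cl:=\cl_N(\kappa)$. Constant multiples of the identity show
that $\cl\gtrsim1$, so we may assume that $N\ge2$. Let $\mathsf H$ be the real symmetric
matrix with
$$\mathsf H_{jj}:=0\quad\text{and}\quad
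\mathsf H_{jk}:=\frac{2\sin(\pi(j-k)/2)}{\pi(j-k)}\quad(j\ne k).$$
It is a Toeplitz matrix with symbol $\sgn\cos$, so $\|\mathsf H\|_{\rm op}\le1$. Let
$\mathsf H^+$ be its strictly upper triangular part. Testing with the vector
$(i^k/\sqrt N)_{k=1}^N$ gives
\begin{equation}\label{H+}
\|\mathsf H^+\|_{\rm op}\ge\frac2{\pi N}\sum_{\substack{1\le l<N\\l\ {\rm odd}}}
\frac{N-l}l\gtrsim\log N.
\end{equation}

With the notation of \eqref{signs}, let $E:=\Sigma\mathsf H\Sigma$,
$\Lambda:=(-\Delta)^{1/2}$ and
$$Qf:=\frac d{d\vez}L_{I+\vez E}^{1/2}f\,\Big|_{\vez=0},\qquad f\in H^1.$$
The operator $Q$ is real and symmetric. Since $\frac32(I+\vez E)\in\ca(2)$ for real
$|\vez|\le1/3$, we have $\|Qf\|\le2\cl\|\nabla f\|$. Differentiating
$\la L_{I+\vez E}^{1/2}f,L_{I+\vez E}^{1/2}g\ra=\la(I+\vez E)\nabla f,\nabla g\ra$ gives
\begin{equation}\label{Q}
\la Qf,\Lambda g\ra+\la\Lambda f,Qg\ra=\la E\nabla f,\nabla g\ra.
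\end{equation}

Fix a real $\chi\in C_c^\infty(\rn)$ with $\|\chi\|=1$. Let
$f_j:=\chi\lambda_j^{-1}\sin\phi_j\,\mathbf e_{\alpha_j}$ and
$T_{jk}:=\la Qf_k,\Lambda f_j\ra$. Since $\nabla f_j=\chi\cos\phi_j\,e_j+o(1)$,
$$\la\Lambda f_j,\Lambda f_k\ra=\la\nabla f_j,\nabla f_k\ra=\tfrac12\delta_{jk}+o(1).$$
Therefore $\|(T_{jk})\|_{\rm op}\le\cl+o(1)$. For $j>k$,
$$|T_{jk}|=|\la f_k,Q\Lambda f_j\ra|\le2\cl\|f_k\|\|\Delta f_j\|=o(1),$$
because $\lambda_j/\lambda_k\to0$. For $j\ne k$, the product $|\cos\phi_j\cos\phi_k|$
tends weak-$*$ to $4/\pi^2$. Hence \eqref{Q} gives
$T_{jk}+T_{kj}=4\pi^{-2}\mathsf H_{jk}+o(1)$ for all $j$ and $k$. It follows that
$(T_{jk})\to4\pi^{-2}\mathsf H^+$ as $M\to\infty$. By \eqref{H+}, $\cl\gtrsim\log N$,
which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small\setlength{\itemsep}{0pt}

\bibitem{AKM19} S. Armstrong, T. Kuusi and J.-C. Mourrat, Quantitative Stochastic
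Homogenization and Large-Scale Regularity, Springer, Cham, 2019.

\bibitem{AHLMT02} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh and Ph. Tchamitchian,
The solution of the Kato square root problem for second order elliptic operators on
$\rn$, Ann. of Math. (2) 156 (2002), 633--654.

\bibitem{AHMT01} P. Auscher, S. Hofmann, A. McIntosh and Ph. Tchamitchian, The Kato
square root problem for higher order elliptic operators and systems on $\rn$,
J. Evol. Equ. 1 (2001), 361--385.

\bibitem{AT98} P. Auscher and Ph. Tchamitchian, Square root problem for divergence
operators and related topics, Ast\'erisque 249 (1998).

\bibitem{AKM06} A. Axelsson, S. Keith and A. McIntosh, Quadratic estimates and
functional calculi of perturbed Dirac operators, Invent. Math. 163 (2006), 455--497.

\bibitem{CD20} A. Carbonaro and O. Dragi\v cevi\'c, Convexity of power functions and
bilinear embedding for divergence-form operators with complex coefficients,
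J. Eur. Math. Soc. 22 (2020), 3175--3221.

\bibitem{CMM82} R. R. Coifman, A. McIntosh and Y. Meyer, L'int\'egrale de Cauchy
d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes,
Ann. of Math. (2) 116 (1982), 361--387.

\bibitem{CR15} D. Cruz-Uribe and C. Rios, The Kato problem for operators with weighted
ellipticity, Trans. Amer. Math. Soc. 367 (2015), 4727--4756.

\bibitem{FS72} C. Fefferman and E. M. Stein, $H^p$ spaces of several variables,
Acta Math. 129 (1972), 137--193.

\bibitem{HMM11} S. Hofmann, S. Mayboroda and A. McIntosh, Second order elliptic
operators with complex bounded measurable coefficients in $L^p$, Sobolev and Hardy
spaces, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 44 (2011), 723--800.

\bibitem{Ka61} T. Kato, Fractional powers of dissipative operators,
J. Math. Soc. Japan 13 (1961), 246--274.

\bibitem{Li62} J.-L. Lions, Espaces d'interpolation et domaines de puissances
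fractionnaires d'op\'erateurs, J. Math. Soc. Japan 14 (1962), 233--241.

\bibitem{MN09} J. Maas and J. van Neerven, Boundedness of Riesz transforms for elliptic
operators on abstract Wiener spaces, J. Funct. Anal. 257 (2009), 2410--2475.

\bibitem{Mc72} A. McIntosh, On the comparability of $A^{1/2}$ and $A^{*1/2}$,
Proc. Amer. Math. Soc. 32 (1972), 430--434.

\bibitem{Mc86} A. McIntosh, Operators which have an $H_\infty$ functional calculus,
Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.

\bibitem{Mei06} T. Mei, Notes on matrix valued paraproducts,
Indiana Univ. Math. J. 55 (2006), 747--760.

\bibitem{Me84} P.-A. Meyer, Transformations de Riesz pour les lois gaussiennes, in:
S\'eminaire de Probabilit\'es XVIII, Lecture Notes in Math. 1059, Springer, 1984, 179--193.

\bibitem{NPTV02} F. Nazarov, G. Pisier, S. Treil and A. Volberg, Sharp estimates in
vector Carleson imbedding theorem and for vector paraproducts,
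J. Reine Angew. Math. 542 (2002), 147--171.

\bibitem{NT97} F. Nazarov and S. Treil, The hunt for a Bellman function: applications to
estimates for singular integral operators and to other classical problems of harmonic
analysis, St. Petersburg Math. J. 8 (1997), 721--824.

\bibitem{Ou26} E. M. Ouhabaz, Weak type $(1,1)$ estimates for Riesz transforms of
elliptic operators and magnetic Schr\"odinger operators, arXiv:2610.19469.

\bibitem{OSS26} Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type
$(1,1)$ bound for the vector Riesz transform, preprint, 2026.

\bibitem{S83} E. M. Stein, Some results in harmonic analysis in $\rn$, for $n\to\infty$,
Bull. Amer. Math. Soc. (N.S.) 9 (1983), 71--73.

\bibitem{YZ16} D. Yang and J. Zhang, Riesz transform characterizations of Hardy spaces
associated to degenerate elliptic operators, Integral Equations Operator Theory 84
(2016), 183--216.

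\end{thebibliography}

\end{document}
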